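\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\renewcommand{\theassumption}{\Alph{assumption}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\wA}{\widehat A}
\newcommand{\wc}{\widehat c}

\title{The growth exponent of maximum agreement subtrees\\ of random binary trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the largest set of leaves on which two independent random binary trees with $n$ labelled leaves agree. For uniform trees, its size is known to lie between the orders $n^{0.4464}$ and $n^{1/2-\varepsilon}$. We prove that it has a growth exponent: there is a constant $\beta$ such that the size equals $n^\beta$ up to a power of $\log n$, both in expectation and with high probability. The same holds for the trees generated by any binary conservative fragmentation chain. This includes the Yule--Harding model, for which we also show that $0.467\le\beta\le0.495$. The proof rests on stopping the fragmentation at an intermediate level.
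\end{abstract}

\noindent\textit{Keywords:} fragmentation chains; growth exponent; maximum agreement subtree; random phylogenetic trees

\section{Introduction}

\subsection{Motivation}

Two evolutionary trees on the same $n$ species are often compared through a \emph{maximum agreement subtree}, that is, a largest set of species on which they induce the same tree \cite{FG,SW}. To decide whether an observed agreement is significant, one needs its typical size for two unrelated trees. Bryant, McKenzie and Steel \cite{BMS} raised this question for the two standard null models, the uniform model and the Yule--Harding model. It is an analogue for trees of Ulam's problem on longest increasing subsequences.

The results known to us bound the expected size by different powers of $n$.
\begin{itemize}
\item For uniform trees, the upper bound $O(n^{1/2})$ is in \cite{BMS}. The exponent in the lower bound was raised from $1/8$ (Bernstein et al.\ \cite{Bernstein}) to $0.366$ (Aldous \cite{Aldous22}) and then to $0.4464$ (Khezeli \cite{Khezeli}). Budzinski and S\'enizergues \cite{BS} lowered the upper bound to $n^{1/2-\varepsilon}$, with $\varepsilon=10^{-338}$.
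\item For Yule--Harding trees, the exponents $0.344$ and $1/2$ are obtained in \cite{Bernstein}.
\end{itemize}
These bounds leave open whether the size behaves like $n^{\beta+o(1)}$ for some $\beta$ at all. In this paper we show that it does, in both models, with an error that is at most polylogarithmic.

\subsection{Organization and results of the paper}

In Section \ref{sec:model}, we describe the random trees as genealogies of conservative fragmentations and collect their elementary properties.

Section \ref{sec:results} contains the results. Let $M_n$ be the size of a maximum agreement subtree and $a(n):=\E[M_n]$. We first show that $M_n$ is within a polylogarithmic factor of $a(n)$, outside an event of very small probability (Theorem \ref{th:conc}). We deduce that $a(nm)$ and $a(n)a(m)$ agree up to such a factor (Theorem \ref{th:mult}). This gives our main result (Theorem \ref{th:exp}):
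\[
a(n)=n^{\beta}(\log n)^{O(1)}\quad\text{and, with high probability,}\quad M_n=n^{\beta}(\log n)^{O(1)}.
\]
For fragmentation chains we also bound $\beta$ (Theorem \ref{th:bounds}). Section \ref{sec:disc} discusses the method and its limits, and Section \ref{sec:proofs} gives the proofs.

Our starting point is an idea that Hoffmann and Krell \cite{HK} used for a statistical purpose. To control an empirical measure of small fragments, they stop the fragmentation at an intermediate size. What remains is a sum of conditionally independent copies of the original problem, whose fluctuation and conditional mean can be handled separately. We use this device to prove Theorem \ref{th:conc}.

\section{The model}\label{sec:model}

\subsection{Trees and agreement sets}

A \emph{tree} on a finite set $I$ is a rooted binary tree whose leaves are labelled bijectively by $I$. The set of labels below a vertex is a \emph{clade}, and we identify a tree with its $2|I|-1$ clades. For a non-empty $J\subset I$, the restriction $t|_J$ is the tree whose clades are the non-empty sets $A\cap J$, with $A$ a clade of $t$. A tree is determined by its restrictions to sets of three labels \cite{SempleSteel}.

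A set $S$ is an \emph{agreement set} of $t$ and $t'$ if $t|_S=t'|_S$. Every subset of an agreement set is an agreement set.

\begin{definition}
A \emph{region} of a tree is a set $B=A\setminus\wA$, where $A$ is a clade and $\wA$ is either empty or a clade strictly contained in $A$. If $\wA\neq\varnothing$, the \emph{side clades} of $B$ are the clades that branch off the path from $A$ down to $\wA$. If $\wA=\varnothing$, the only side clade is $A$.
\end{definition}

A region always comes with its pair $(A,\wA)$. It is the disjoint union of its side clades. A tree with at most $N$ leaves has at most $4N^2$ regions.

\subsection{Fragmentation trees}

We consider two kinds of random tree $T_I$ on a finite set $I\subset\mathbb N$.

\textit{Fragmentation chains.} Let $\xi$ be a random variable with values in $(0,1)$. Split $[0,1]$ into two intervals of lengths $\xi$ and $1-\xi$, and split each of these in the same way, independently and indefinitely. This is a binary conservative fragmentation chain \cite{Bertoin,HK}. Throw independent uniform points $U_1,U_2,\ldots$ into $[0,1]$. The clades of $T_I$ are the non-empty sets $\{i\in I:U_i\in F\}$, where $F$ runs over all fragments. Two given points lie in the same fragment of generation $h$ with probability $\rho^h$, where
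\[
\rho:=\E[\xi^2+(1-\xi)^2]<1 .
\]
Hence $T_I$ is well defined, and
\begin{equation}\label{eq:height}
\PP[T_I\text{ has height}>h]\le|I|^2\rho^h .
\end{equation}
A uniform $\xi$ gives the Yule--Harding model.

\textit{The uniform model.} Here $T_I$ is uniform among the $(2|I|-3)!!$ trees on $I$. This is also a fragmentation tree, but its dislocation measure is infinite \cite{Aldous96}.

\begin{assumption}\label{ass}
The trees $T$ and $T'$ are independent. Each follows either the uniform model or the model of a fragmentation chain. The two models need not be the same.
\end{assumption}

We use the following standard properties; see \cite{Aldous96}.
\begin{itemize}
\item[(P1)] The law of $T_I$ is invariant under relabelling, and $T_I|_J$ has the law of $T_J$.
\item[(P2)] Let $I_1,\ldots,I_k\subset I$ be disjoint. Condition on their being clades of $T_I$, and on the tree obtained by collapsing each of them to a leaf. Then the trees $T_I|_{I_i}$ are independent, with the laws of the $T_{I_i}$.
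\item[(P3)] In the uniform model, condition on $\wA\subsetneq A$ being clades. Collapsing $\wA$ to a leaf $*$ in $T_I|_A$ gives a uniform tree on $(A\setminus\wA)\cup\{*\}$.
\end{itemize}
Property (P2) is the branching property. It holds because the probability of a tree is a product over its internal vertices of factors that depend only on the sizes of the two children. Property (P3) is immediate by counting.

\subsection{First estimates}

For a set of labels $J$, let $M(J)$ be the largest size of an agreement set of $T$ and $T'$ contained in $J$, with $M(\varnothing)=0$. Write $[n]:=\{1,\ldots,n\}$, $M_n:=M([n])$ and $a(n):=\E[M_n]$. The set function $M$ is non-decreasing, and $M(J_1\cup J_2)\le M(J_1)+M(J_2)$. By (P1), $a$ is non-decreasing and
\begin{equation}\label{eq:sub}
1\le a(n)\le n,\qquad a(kn)\le k\,a(n)\qquad(k,n\ge1).
\end{equation}
An unlabelled tree with $k$ leaves has at most $2^{k-1}$ automorphisms, so no tree on $[k]$ has probability more than $2^{k-1}/k!$. As in \cite{BMS,Bernstein}, it follows that $\PP[M_n\ge k]\le\binom nk2^{k}/k!\le(2e^2n/k^2)^k$, whence
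\begin{equation}\label{eq:half}
a(n)=O(n^{1/2}).
\end{equation}

We use the word \emph{cell} for a region in the uniform model, and for a clade in the model of a chain. Properties (P1)--(P3) and the independence of $T$ and $T'$ give the following fact.
\begin{itemize}
\item[(P4)] Given that a fixed $B$ is a cell of $T$ and a fixed $B'$ is a cell of $T'$, the variable $M(B\cap B')$ has the law of $M_{|B\cap B'|}$.
\end{itemize}

\section{Main results}\label{sec:results}

The constants below depend only on the two models.

\subsection{Concentration around the mean}

\begin{theorem}\label{th:conc}
Under Assumption \ref{ass}, there is a constant $C$ such that, for all $N\ge3$ and $1\le j\le N$,
\[
\PP\bigl[(\log N)^{-C}a(j)\le M_j\le(\log N)^{C}a(j)\bigr]\ge1-N^{-9}.
\]
\end{theorem}

\subsection{The growth exponent}

\begin{theorem}\label{th:mult}
Under Assumption \ref{ass}, there is a constant $C$ such that, for all $n,m\ge2$,
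\[
(\log nm)^{-C}\le\frac{a(nm)}{a(n)\,a(m)}\le(\log nm)^{C}.
\]
\end{theorem}

\begin{theorem}\label{th:exp}
Under Assumption \ref{ass}, there are constants $\beta\in(0,1/2]$ and $C$ such that, for all $n\ge3$,
\begin{equation}\label{eq:main1}
n^\beta(\log n)^{-C}\le\E[M_n]\le n^\beta(\log n)^{C}
\end{equation}
and
\begin{equation}\label{eq:main2}
\PP\bigl[n^\beta(\log n)^{-C}\le M_n\le n^\beta(\log n)^{C}\bigr]\ge1-n^{-2}.
\end{equation}
Both statements also hold for two independent uniform unrooted binary trees with $n$ labelled leaves, with the same $\beta$ as for two uniform rooted trees.
\end{theorem}

In particular, $\log M_n/\log n\to\beta$ almost surely, however the trees for different $n$ are coupled. For uniform trees, the bounds of \cite{Khezeli,BS} become $0.4464\le\beta<1/2$.

\subsection{Bounds for fragmentation chains}

\begin{theorem}\label{th:bounds}
Let $T$ and $T'$ be independent and generated by fragmentation chains, with splitting variables $\xi$ and $\xi'$.
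\begin{itemize}
\item If the law of $\xi$ has no atom, then $\beta<1/2$.
\item If both trees follow the Yule--Harding model, then $0.467\le\beta\le0.495$.
\end{itemize}
\end{theorem}

\section{Discussion}\label{sec:disc}

\subsection{Concerning Theorems \ref{th:conc} and \ref{th:mult}}

The lower bounds of \cite{Aldous22,Khezeli} come from recursive constructions. These match pieces of the two trees without looking inside them, so the pieces remain independent copies of the whole. An optimal agreement set is not built in this way. It depends on the inside of the pieces that it uses, and the branching property does not apply to them. This is the obstacle to a direct subadditivity argument.

We get around it by noting that there are only polynomially many pairs of regions. Theorem \ref{th:conc} therefore holds for all of them at once, and it no longer matters how the optimal set selects its pieces. Theorem \ref{th:conc} itself requires only an inequality between $M_n$ and a sum over pieces. To that sum the intermediate-level argument of \cite{HK} applies, with Rosenthal's inequality in place of their variance bound. The renewal theorem, which identifies the conditional mean in \cite{HK}, has no counterpart here; the mean is only compared with itself at other scales.

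Decomposing a uniform tree along the subtree spanned by tagged leaves is a classical tool \cite{Aldous94}, also used in \cite{Aldous22,BS}. Combining concentration with coarse graining is familiar from first-passage percolation \cite{Alexander}.

\subsection{Concerning Theorem \ref{th:exp}}

By \eqref{eq:main1}, the ratio $\log a(n)/\log n$ approximates $\beta$ with an error $O(\log\log n/\log n)$. We do not determine $\beta$, and we do not improve its numerical bounds in the uniform model. We also do not know whether the logarithmic factors can be removed, or whether $n^{-\beta}M_n$ converges in law. For a related problem involving a single tree, the longest increasing subsequence of Brownian separable permutons, such a limit theorem is proved in \cite{ABBDS}. The largest common subtree of two \emph{unlabelled} trees is a different problem, treated in \cite{AABDK}.

\subsection{Concerning Theorem \ref{th:bounds}}

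Both bounds come from the recursion of Steel and Warnow \cite{SW}. For the lower bound we match the children of the two roots in order of size, in the spirit of \cite{Khezeli}. For the upper bound we exploit the fact that the two trees rarely split in nearly equal proportions, which is also the mechanism behind \cite{BS}. Some randomness of this kind is needed: for two randomly labelled copies of one fixed shape, the expected size has order $n^{1/2}$ \cite{MS}.

\section{Proofs}\label{sec:proofs}

It suffices to prove Theorems \ref{th:conc} and \ref{th:mult} when $N$, respectively $N=nm$, is large, since the other cases are covered by increasing $C$. We call a quantity \emph{polylogarithmic} if it is at most $(\log N)^C$ for some constant $C$. Set
\[
p:=\lceil10\log N\rceil,\qquad\varepsilon_N:=N^{-p},\qquad H:=\lceil c_0\log^2N\rceil .
\]
We fix the constant $c_0$ so large that, for large $N$,
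\begin{equation}\label{eq:H}
100N^5(\rho^H+2^{-H})\le\varepsilon_N .
\end{equation}
Here $\rho$ is the largest of the constants in \eqref{eq:height} for the chains involved, and $\rho=0$ if there is none.

\subsection{Preliminaries: Cutting and gluing agreement sets}

The two lemmas of this section are deterministic. In both, $t$ and $t'$ are trees on the same set.

\begin{lemma}\label{lem:cut}
Let $S$ be an agreement set and $L$ an integer with $1\le L\le|S|$. For some $k\ge|S|/(4L)$, there are disjoint regions $B_1,\ldots,B_k$ of $t$ and disjoint regions $B'_1,\ldots,B'_k$ of $t'$ such that $|S\cap B_i\cap B'_i|\ge L$ for every $i$.
\end{lemma}

\begin{proof}
Let $\tau:=t|_S=t'|_S$. Call a clade of $\tau$ \emph{heavy} if it has at least $L$ elements, and \emph{light} otherwise. Let $h\ge1$ be the number of minimal heavy clades. Each of them has fewer than $2L$ elements. Exactly $h-1$ heavy clades have two heavy children. The remaining heavy clades have one heavy and one light child, and they form at most $2h-1$ maximal paths.

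Go down each path and divide it into consecutive segments, closing a segment as soon as its light children contain at least $L$ elements in total. A closed segment defines a region $c\setminus\wc$ of $\tau$, where $c$ is its top vertex and $\wc$ is the heavy child of its bottom vertex. Add to these the minimal heavy clades $c$, with $\wc=\varnothing$. We obtain $k\ge h$ regions, each of size in $[L,2L)$. Each path leaves fewer than $L$ elements unused, so
\[
|S|\le2kL+2hL\le4kL .
\]
For two distinct regions of this family, either their clades $c$ are disjoint, or the clade $c$ of one is contained in the clade $\wc$ of the other.

For a clade $c$ of $\tau$, let $c^t$ be the smallest clade of $t$ containing it, and put $\varnothing^t:=\varnothing$. Then $c^t\cap S=c$, so the map $c\mapsto c^t$ preserves inclusion and disjointness. The sets $c^t\setminus\wc^{\,t}$ are therefore disjoint regions of $t$, and each contains the corresponding $c\setminus\wc$. The same construction works in $t'$.
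\end{proof}

\begin{lemma}\label{lem:glue}
Let $B_1,\ldots,B_k$ be disjoint regions of $t$, and $B'_1,\ldots,B'_k$ disjoint regions of $t'$. Suppose that there is an agreement set $\{x_1,\ldots,x_k\}$ with $x_i\in B_i\cap B'_i$. Let $A_i\subset B_i$ be a clade of $t$, $A'_i\subset B'_i$ a clade of $t'$, and $S_i\subset A_i\cap A'_i$ an agreement set. Then $S_1\cup\cdots\cup S_k$ is an agreement set.
\end{lemma}

\begin{proof}
We check that $t$ and $t'$ agree on every triple of the union. This is clear if the triple lies in one $S_i$. If exactly two of its elements lie in $S_i$, then these two form a clade of the triple in both trees, because $A_i$ and $A'_i$ do not contain the third.

For the remaining case, let $B=A\setminus\wA$ be a region and $y,z\notin B$. We claim that the tree induced on $\{x,y,z\}$ has the same form for all $x\in B$. If $y,z\in\wA$, then $\{y,z\}$ is a clade of it. If $y\in\wA$ and $z\notin A$, then $\{x,y\}$ is a clade of it. If $y,z\notin A$, it is obtained by collapsing $A$ to the leaf $x$. This proves the claim.

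Now take a triple with elements in three different sets $S_i$. By the claim, we may replace its elements one at a time by the corresponding $x_i$ without changing the induced tree, in either $t$ or $t'$. The two trees agree on the resulting triple.
\end{proof}

\subsection{Preliminaries: Three estimates for random trees}

The first estimate shows that $a$ grows at least like a power.

\begin{lemma}\label{lem:growth}
There is an integer $D\ge2$ such that $a(Dj)\ge\frac32a(j)$ for all $j\ge1$.
\end{lemma}

\begin{proof}
Take trees on $[n]$ and tag the labels $1$ and $2$. Let $A_1\ni1$ and $A_2\ni2$ be the two children of the smallest clade of $T$ that contains both. Define $A'_1,A'_2$ from $T'$ in the same way. The union of an agreement set in $A_1\cap A'_1$ and one in $A_2\cap A'_2$ is an agreement set. So, by (P1) and (P2),
\[
a(n)\ge\E\bigl[a(|A_1\cap A'_1|)\bigr]+\E\bigl[a(|A_2\cap A'_2|)\bigr].
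\]
Couple the trees consistently in $n$. The indicators $1_{\{l\in A_i\}}$, $l\ge3$, form an exchangeable sequence, and its limiting frequency is almost surely positive. For a chain, this frequency is the length of a fragment. In the uniform model, the next leaf is grafted on a uniform edge, including the edge above the root. The number $2|A_i|-1$ of edges belonging to $A_i$ then evolves as a P\'olya urn, and the frequency has a Beta$(1/2,1)$ law.

By independence and de Finetti's theorem, $|A_i\cap A'_i|/n$ converges almost surely to a product of two such frequencies. Hence there are $\delta>0$ and $n_0$ such that $\PP[|A_i\cap A'_i|\ge\delta n]\ge3/4$ for $n\ge n_0$ and $i=1,2$. Any integer $D\ge\max\{2,n_0,1/\delta\}$ will do.
\end{proof}

The second estimate provides the intermediate level at which we stop the fragmentation.

\begin{lemma}\label{lem:stop}
Let $k\ge1$ be an integer, $K:=kH$ and $K<j\le N$. For a tree $T$ on $[j]$ from either model, there is a partition $\mathcal P$ of $[j]$, determined by $T$, with the following properties.
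\begin{itemize}
\item Given $\mathcal P$, the trees $T|_B$, $B\in\mathcal P$, are independent and follow the model of $T$.
\item With probability at least $1-\varepsilon_N$, there are at most $3KH$ blocks and each has at most $j/k$ elements.
\end{itemize}
\end{lemma}

\begin{proof}
Tag the labels in $[K]$ and make each of them a block.

For a chain, the other blocks are the maximal clades that contain no tagged label. The first property follows from (P2). If the height of $T$ is at most $H$, there are at most $K+KH$ blocks.

In the uniform model, each untagged label branches off one of the $2K-1$ edges of $T|_{[K]}$, counting an edge above the root. Group these labels by edge. The group $B_e$ of an edge $e$ is empty or is a region of $T$. Given $T|_{[K]}$ and the groups, choosing $T$ amounts to choosing, for each $e$, an ordered list of trees whose label sets partition $B_e$. Such a list is the same thing as a tree on $B_e\cup\{*\}$. These trees are thus independent and uniform, and so are their restrictions to the $B_e$. There are at most $3K$ blocks.

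In both cases, every untagged block is a region that avoids $[K]$. Given the unlabelled shape of $T$, the labels are placed uniformly. A given region with more than $j/k$ leaves therefore avoids $[K]$ with probability at most $(1-1/k)^K\le e^{-H}$. By \eqref{eq:height} and \eqref{eq:H}, the second property fails with probability at most $N^2\rho^H+4N^2e^{-H}\le\varepsilon_N$.
\end{proof}

The third estimate says that every region has a large side clade.

\begin{lemma}\label{lem:side}
Let $T$ and $T'$ be trees on $[j]$, with $j\le N$. With probability at least $1-\varepsilon_N$, the following holds for all regions $B$ of $T$ and $B'$ of $T'$. Some side clade $A$ of $B$ satisfies $|A\cap B'|\ge|B\cap B'|/H$, and some side clade $A'$ of $B'$ satisfies $|B\cap A'|\ge|B\cap B'|/H$.
\end{lemma}

\begin{proof}
By symmetry we consider only the first assertion. For a chain, it holds whenever $T$ has height at most $H$.

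Let $T$ be uniform, and set
\[
u_i:=4^{-i}\binom{2i}{i},\qquad q_i:=u_{i-1}-u_i=\frac{u_{i-1}}{2i}.
\]
There are $i!\,2^iq_i$ trees on $i$ labels, and $r!\,2^ru_r$ trees on $r+1$ labels. In a uniform tree on $r$ labels and an extra label $*$, consider the clades that branch off the path from the root to $*$. They have successive sizes $i_1,\ldots,i_l$, with sum $r$, with probability $q_{i_1}\cdots q_{i_l}/u_r$.

For an integer $L\ge1$, we have $\sum_{i\le L}q_i=1-u_L$ and $\sum_{i\le L}iq_i=Lu_L$. Since $2^{i/L}\le1+i/L$ for $i\le L$, the weights $q_i2^{i/L}$, $i\le L$, have sum at most $1$. They are the step law of a possibly defective renewal process, which visits $r$ with probability at most $1$. Consequently,
\begin{equation}\label{eq:spine}
\PP[\text{all the sizes are at most }L]\le2^{-r/L}/u_r\le2\sqrt r\,2^{-r/L}.
\end{equation}

Now condition on $T'$, fix one of its regions $B'$, and condition on a fixed pair $(A_0,\wA_0)$ defining a region $B$ of $T$. Put $r:=|B\cap B'|$. The assertion is trivial if $\wA_0=\varnothing$ or $r\le H$. Otherwise, by (P3) and (P1), we may apply \eqref{eq:spine} to the labels $(B\cap B')\cup\{*\}$, with $L=\lfloor r/H\rfloor$. The conditional probability of failure is at most $2\sqrt N\,2^{-H}$. There are at most $16N^4$ pairs of regions, and \eqref{eq:H} concludes the proof.
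\end{proof}

\subsection{Proof of Theorem \ref{th:conc}}

We use Rosenthal's inequality in the following form \cite{JSZ}. There is an absolute constant $c_1\ge1$ such that, for independent non-negative variables $Y_i$ and $p\ge2$,
\begin{equation}\label{eq:ros}
\Bigl\|\sum_iY_i\Bigr\|_p\le c_1p\Bigl(\sum_i\E[Y_i]+\Bigl(\sum_i\E[Y_i^p]\Bigr)^{1/p}\Bigr).
\end{equation}
By Lemma \ref{lem:growth}, there is a polylogarithmic integer $k\ge2$, a power of $D$, such that
\begin{equation}\label{eq:k}
a(kj)\ge4c_1p\,a(j)\qquad\text{for all }j\ge1 .
\end{equation}
Set $K:=kH$ and $\Lambda_1:=1+3c_1pKH$.

\medskip\noindent\textit{Step} 1: \textit{Stopping the second tree.}
For a tree $t'$ on a set $I$, let $g(t')$ be the expected size of a largest agreement set of $T_I$ and $t'$. By (P1), $g$ does not increase under restriction, and $g(t')\le\sum_Bg(t'|_B)$ for every partition of $I$ into blocks $B$. Define
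\[
\gamma(j):=\|g(T'_{[j]})\|_p,\qquad\mu(j):=\|M_j\|_p .
\]
Both are non-decreasing in $j$ and at most $j$.

Let $K<j\le N$ and $j':=\lfloor j/k\rfloor$. Apply Lemma \ref{lem:stop} to $T'$. On the exceptional event of that lemma we use $g\le N$, so this event contributes at most $N\varepsilon_N^{1/p}=1$ to $\gamma(j)$. On its complement, we apply \eqref{eq:ros} conditionally on the partition. There are at most $N$ blocks and $N^{1/p}\le2$, so
\[
\gamma(j)\le1+c_1p\bigl(3KH\,a(j')+2\gamma(j')\bigr)\le\Lambda_1a(j)+2c_1p\,\gamma(j').
\]
For $j\le K$, we have $\gamma(j)\le K\le\Lambda_1$. Since $4c_1p\,a(j')\le a(j)$ by \eqref{eq:k}, induction on $j$ yields
\begin{equation}\label{eq:gamma}
\gamma(j)\le2\Lambda_1a(j),\qquad1\le j\le N.
\end{equation}

\medskip\noindent\textit{Step} 2: \textit{Stopping the first tree.}
Now let $\mathcal P$ be the partition that Lemma \ref{lem:stop} associates with $T$. We have $M_j\le\sum_{B\in\mathcal P}M(B)$. Given $\mathcal P$ and $T'$, the summands are independent, with means $g(T'|_B)$. Given $\mathcal P$ alone, $g(T'|_B)$ has $L^p$ norm $\gamma(|B|)$ and $M(B)$ has $L^p$ norm $\mu(|B|)$. We apply \eqref{eq:ros} conditionally on $(\mathcal P,T')$, and then Minkowski's inequality. Treating the exceptional event as in Step 1, we get
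\[
\mu(j)\le1+c_1p\bigl(3KH\,\gamma(j')+2\mu(j')\bigr)\le2\Lambda_1^2a(j)+2c_1p\,\mu(j'),
\]
where we have used \eqref{eq:gamma}. The same induction gives
\begin{equation}\label{eq:mu}
\|M_j\|_p\le\Lambda_2a(j),\qquad1\le j\le N,
\end{equation}
with the polylogarithmic factor $\Lambda_2:=4\Lambda_1^2$. By Markov's inequality,
\[
\PP[M_j>e\Lambda_2a(j)]\le e^{-p}\le N^{-10}.
\]

\medskip\noindent\textit{Step} 3: \textit{Many large fragments.}
We turn to the lower tail. Introduce the polylogarithmic integers
\[
\ell:=\lceil4\Lambda_2^2H\rceil,\qquad W:=512\,\ell^2H^2 .
\]
If $j<4WH$, then $M_j\ge1\ge a(j)/(4WH)$ and there is nothing to prove. So let $j\ge4WH$, and put $Q:=\lfloor j/(4\ell H)\rfloor\ge j/(8\ell H)$.

Freeze each tree at the threshold $Q$. That is, let $\mathcal U$ and $\mathcal U'$ be the partitions of $[j]$ into the maximal clades of size at most $Q$ of $T$ and of $T'$. Call a block \emph{large} if it has more than $Q/2$ elements.

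Lemma \ref{lem:cut}, applied with $t=t'=T$, $S=[j]$ and $L=QH$, gives at least $\ell$ disjoint regions of $T$ of size at least $QH$. On the event of Lemma \ref{lem:side}, used with $B'=[j]$, each of them contains a clade of size at least $Q$. Starting from this clade, move to the larger child until the size is at most $Q$. The clade so reached is a large block of $\mathcal U$. The same argument applies to $T'$. Thus, with probability at least $1-\varepsilon_N$, both partitions have at least $\ell$ large blocks.

Given the two unlabelled shapes, the intersection of a large block of $\mathcal U$ with one of $\mathcal U'$ has a hypergeometric size, with mean at least $Q^2/(4j)\ge2j/W$. The Chernoff bound is valid for this law \cite{Hoeffding}. It shows that the size is less than $j/W$ with probability at most $e^{-j/(4W)}\le e^{-H}$. By \eqref{eq:H}, with probability at least $1-\varepsilon_N$, all these intersections have at least $j/W$ elements.

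\medskip\noindent\textit{Step} 4: \textit{The lower tail.}
The two conclusions of Step 3 depend only on $(\mathcal U,\mathcal U')$. When they hold, choose distinct large blocks $A_1,\ldots,A_\ell$ of $\mathcal U$ and $A'_1,\ldots,A'_\ell$ of $\mathcal U'$, as functions of the two partitions. By (P1) and (P2), the variables $M(A_i\cap A'_i)$ are conditionally independent, with the laws of $M_{|A_i\cap A'_i|}$. By \eqref{eq:sub}, their conditional means are at least $a(j)/W$.

By \eqref{eq:mu} and the Paley--Zygmund inequality, each of them is at least half its mean with conditional probability at least $1/(4\Lambda_2^2)$. Since $M_j$ dominates all of them,
\[
\PP\Bigl[M_j<\frac{a(j)}{2W}\Bigr]\le2\varepsilon_N+\Bigl(1-\frac1{4\Lambda_2^2}\Bigr)^{\ell}\le2\varepsilon_N+e^{-H}\le N^{-10}.
\]
Together with Step 2, this proves Theorem \ref{th:conc}. \qed

\subsection{Proof of Theorem \ref{th:mult}}

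Let $N=nm$ and let $T,T'$ be trees on $[N]$. Let $J$ be a uniform subset of $[N]$ of size $n$, independent of the trees. By (P1), $M(J)$ has the law of $M_n$. Write $\Lambda_0$ for the factor $(\log N)^C$ in Theorem \ref{th:conc}, and set $\Lambda:=H^2\Lambda_0$.

\medskip\noindent\textit{Step} 1: \textit{Bounds that hold for all regions.}
We claim that, for large $N$, the following statements hold together with positive probability. In (i)--(iii), $B$ and $B'$ are arbitrary regions of $T$ and $T'$, and $I:=B\cap B'$.
\begin{itemize}
\item[(i)] We have $M(I)\le\Lambda a(|I|)$.
\item[(ii)] There are clades $A\subset B$ of $T$ and $A'\subset B'$ of $T'$ with $M(A\cap A')\ge a(|I|)/\Lambda$.
\item[(iii)] If $|I|\ge Hm$, then $I\cap J\ne\varnothing$. If $|I|\le m$, then $|I\cap J|<H$.
\item[(iv)] We have $a(N)/\Lambda\le M_N\le\Lambda a(N)$ and $a(n)/\Lambda\le M(J)\le\Lambda a(n)$.
\end{itemize}
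Statement (iv) fails with probability at most $2N^{-9}$, by Theorem \ref{th:conc}. By (P4) and the same theorem, the expected number of pairs of cells $(F,F')$ that violate
\begin{equation}\label{eq:cells}
a(|F\cap F'|)/\Lambda_0\le M(F\cap F')\le\Lambda_0a(|F\cap F'|)
\end{equation}
is at most $16N^4\cdot N^{-9}$. So, with probability tending to $1$, all pairs of cells satisfy \eqref{eq:cells}, any tree generated by a chain has height at most $H$, and the event of Lemma \ref{lem:side} occurs.

In that case every region is a union of at most $H$ cells, and (i) follows from the subadditivity of $M$. Next, Lemma \ref{lem:side} gives a side clade $A$ of $B$ with $|A\cap B'|\ge|I|/H$. Applied again, to the regions $A$ and $B'$, it gives a side clade $A'$ of $B'$ with $|A\cap A'|\ge|I|/H^2$. Clades are cells, so \eqref{eq:cells} and \eqref{eq:sub} give (ii).

For (iii), condition on the trees. If $|I|\ge Hm$, then $J$ misses $I$ with probability at most $(1-|I|/N)^n\le e^{-H}$. If $|I|\le m$, then $|I\cap J|\ge H$ has probability at most $\binom mHm^{-H}\le1/H!$. A union bound over the pairs of regions proves the claim.

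We now fix an outcome for which (i)--(iv) hold.

\medskip\noindent\textit{Step} 2: \textit{Refining an agreement set of the sample.}
Let $S\subset J$ be an agreement set of size $M(J)$. If $|S|<H$, then $a(n)\le\Lambda H$ by (iv), and so $a(N)\ge a(m)\ge a(n)a(m)/(\Lambda H)$.

Otherwise, apply Lemma \ref{lem:cut} with $L=H$. It gives at least $|S|/(4H)$ pairs of regions $(B_i,B'_i)$, and each $B_i\cap B'_i$ contains at least $H$ elements of $J$. By (iii), $|B_i\cap B'_i|>m$. By (ii), there are clades $A_i\subset B_i$ and $A'_i\subset B'_i$ whose intersection contains an agreement set of size at least $a(m)/\Lambda$. Lemma \ref{lem:glue}, with any $x_i\in S\cap B_i\cap B'_i$, shows that the union of these sets is an agreement set. Hence $M_N\ge M(J)a(m)/(4H\Lambda)$. By (iv), we have in both cases
\[
a(N)\ge\frac{a(n)a(m)}{4H\Lambda^3}.
\]

\medskip\noindent\textit{Step} 3: \textit{Coarsening an agreement set of the whole trees.}
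Now let $S$ be an agreement set of size $M_N$, and put $L:=\lfloor\Lambda Ha(m)\rfloor+1$. Suppose that $|S|\ge L$. Lemma \ref{lem:cut} gives at least $|S|/(4L)$ pairs of regions with
\[
M(B_i\cap B'_i)\ge L>\Lambda a(Hm),
\]
where we have used \eqref{eq:sub}. By (i), $|B_i\cap B'_i|>Hm$. By (iii), each $B_i\cap B'_i$ contains an element of $J$. Single leaves are clades, so Lemma \ref{lem:glue} shows that these elements form an agreement set. Hence $M_N\le4L\,M(J)$. This inequality is also true when $|S|<L$. Since $L\le2\Lambda Ha(m)$, statement (iv) gives
\[
a(N)\le8H\Lambda^3a(n)a(m).
\]
As $H$ and $\Lambda$ are polylogarithmic, Theorem \ref{th:mult} follows. \qed

\subsection{Proof of Theorem \ref{th:exp}}

\noindent\textit{Step} 1: \textit{The mean.}
We use the classical doubling argument for nearly additive sequences; compare \cite{dBE}. Let $b(n):=\log a(n)$. For $n\ge2$ and $i\ge0$, Theorem \ref{th:mult} gives
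\[
\bigl|2^{-i-1}b(n^{2^{i+1}})-2^{-i}b(n^{2^i})\bigr|\le C2^{-i-1}\bigl((i+1)\log2+\log\log n\bigr).
\]
The limit $\varphi(n):=\lim_i2^{-i}b(n^{2^i})$ therefore exists, and
\begin{equation}\label{eq:phi}
|b(n)-\varphi(n)|\le C(2\log2+\log\log n).
\end{equation}
The function $\varphi$ is non-decreasing. Theorem \ref{th:mult}, applied to $n^{2^i}$ and $m^{2^i}$, shows that $\varphi(nm)=\varphi(n)+\varphi(m)$. If $2^r\le n^l<2^{r+1}$, it follows that $r\varphi(2)\le l\varphi(n)\le(r+1)\varphi(2)$. Letting $l\to\infty$, we get $\varphi(n)=\beta\log n$ with $\beta:=\varphi(2)/\log2$.

Now \eqref{eq:phi} gives \eqref{eq:main1}. We have $\beta>0$ by Lemma \ref{lem:growth} and $\beta\le1/2$ by \eqref{eq:half}. Theorem \ref{th:conc}, with $j=N=n$, gives \eqref{eq:main2}.

\medskip\noindent\textit{Step} 2: \textit{Unrooted trees.}
Take two independent uniform unrooted trees on $[n]$. Deleting the leaf $i$ and rooting each tree at its neighbour produces two independent uniform rooted trees on $[n]\setminus\{i\}$. Let $M^{(i)}$ be the size of their largest agreement set; it has the law of $M_{n-1}$.

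A set $S\not\ni i$ is an agreement set of these rooted trees if and only if $S\cup\{i\}$ is one of the unrooted trees. The unrooted size is thus $1+\max_iM^{(i)}$. Theorem \ref{th:conc}, \eqref{eq:main1} and a union bound over $i$ give \eqref{eq:main2} for this variable. Since it is at most $n$, \eqref{eq:main1} follows for it too, after increasing $C$. \qed

\subsection{Proof of Theorem \ref{th:bounds}}

Let $R_1,R_2$ be the children of the root of $T$, and $R'_1,R'_2$ those of $T'$, for trees on $[n]$ with $n\ge2$. Write $R_{il}:=R_i\cap R'_l$. An agreement set is either contained in one of the four children, or it is split in the same way by the two roots. This gives the recursion of \cite{SW}:
\begin{equation}\label{eq:rec}
M_n=\max\bigl\{M(R_1),M(R_2),M(R'_1),M(R'_2),\,M(R_{11})+M(R_{22}),\,M(R_{12})+M(R_{21})\bigr\}.
\end{equation}
Put $(\xi_1,\xi_2):=(\xi,1-\xi)$, and similarly for $\xi'$. Up to the numbering of the children, the proportions $|R_{il}|/n$ converge jointly in law to $\xi_i\xi'_l$.

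\medskip\noindent\textit{Step} 1: \textit{A criterion for upper bounds.}
In the rest of the proof, $p\ge1$ is a fixed number. For $s>0$, set
\begin{align*}
\theta(s,p):={}&\E\bigl[\xi_1^{sp}+\xi_2^{sp}+(\xi'_1)^{sp}+(\xi'_2)^{sp}\bigr]\\
&+\E\bigl[\bigl((\xi_1\xi'_1)^s+(\xi_2\xi'_2)^s\bigr)^p\bigr]
+\E\bigl[\bigl((\xi_1\xi'_2)^s+(\xi_2\xi'_1)^s\bigr)^p\bigr].
\end{align*}
We claim that $\theta(s,p)<1$ implies $\beta\le s$.

Suppose that $\|M_j\|_p\le cj^s$ for all $j<n$. Bound the $p$th power of the maximum in \eqref{eq:rec} by the sum of the six $p$th powers. For each of the first four terms, condition on the set involved. For the last two, condition on all four children and use Minkowski's inequality. By (P1) and (P2), we obtain $\E[M_n^p]\le(cn^s)^p\theta_n$. Here $\theta_n$ is defined like $\theta(s,p)$, with $|R_i|/n$, $|R'_l|/n$ and $|R_{il}|/n$ in place of $\xi_i$, $\xi'_l$ and $\xi_i\xi'_l$.

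By bounded convergence, $\theta_n\to\theta(s,p)<1$, so $\theta_n\le1$ for $n\ge n_0$. Choosing $c$ large enough to cover $j<n_0$, we get $\|M_n\|_p\le cn^s$ for all $n$ by induction. This proves the claim.

At $s=1/2$, the Cauchy--Schwarz inequality shows that the two inner sums in $\theta$ are at most $1$. Equality requires $\xi=\xi'$ for the first and $\xi=1-\xi'$ for the second. If $\xi$ has no atom, these events are null, so $\theta(1/2,p)\to0$ as $p\to\infty$. By continuity in $s$, we have $\theta(s,p)<1$ for some $p$ and some $s<1/2$.

\medskip\noindent\textit{Step} 2: \textit{The upper bound for Yule--Harding trees.}
Take $s=0.495$ and $p=100$. The first expectation in $\theta$ equals $4/50.5$, and the other two are equal to each other. Write $\xi=\cos^2\phi$ and $\xi'=\cos^2\phi'$, where $\phi$ and $\phi'$ have density $\sin2x$ on $(0,\pi/2)$. By concavity,
\[
(\xi_1\xi'_1)^s+(\xi_2\xi'_2)^s\le2^{1-2s}\Bigl(\sqrt{\xi_1\xi'_1}+\sqrt{\xi_2\xi'_2}\Bigr)^{2s}=2^{1-2s}\cos^{2s}(\phi-\phi').
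\]
The density of $\phi-\phi'$ is at most $\int_0^{\pi/2}\sin^22x\,\mathrm dx=\pi/4$, and $\cos x\le e^{-x^2/2}$ for $|x|\le\pi/2$. Since $(1-2s)p=1$ and $2sp=99$,
\[
\theta(s,p)\le\frac4{50.5}+2\cdot2\cdot\frac\pi4\sqrt{\frac{2\pi}{99}}<0.08+0.80<1 .
\]

\medskip\noindent\textit{Step} 3: \textit{The lower bound for Yule--Harding trees.}
Number the children so that $|R_1|\ge|R_2|$ and $|R'_1|\ge|R'_2|$. By \eqref{eq:rec}, (P1) and (P2),
\[
a(n)\ge\E\bigl[a(|R_{11}|)+a(|R_{22}|)\bigr].
\]
The limits of $|R_1|/n$ and $|R'_1|/n$ are independent and uniform on $[1/2,1]$. Hence
\[
\E\Bigl[\Bigl(\frac{|R_{11}|}n\Bigr)^s+\Bigl(\frac{|R_{22}|}n\Bigr)^s\Bigr]\longrightarrow\frac{(2-2^{-s})^2+2^{-2s}}{(1+s)^2}.
\]
For $s=0.467$, the numerator exceeds $2.1529$ and the denominator is less than $2.1521$. The left-hand side is therefore at least $1$ for all large $n$. Induction, started with a small enough $c>0$, gives $a(n)\ge cn^s$ for all $n$. Thus $\beta\ge0.467$. \qed

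\end{document}
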